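\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newenvironment{proof}[1][Proof]{\textbf{#1.} }{\ \rule{0.5em}{0.5em}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}

\begin{document}

\title{\textbf{On the Gaps of the Polyharmonic Operator with a Nonsmooth Periodic Potential}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the operator $(-\Delta)^l+q(x)$, $l\geq1$, in $\mathbb{R}^d$, $d\geq4$, has finitely many spectral gaps for every bounded periodic potential and every lattice, provided that $d<8l-1$. For $l=1$ this is the Bethe--Sommerfeld conjecture for bounded potentials in dimensions $4$, $5$ and $6$. In the remaining dimensions we prove the same for $q\in W_2^s$ with $s>\frac12(d+1)(d+3-8l)-1$, in place of an exponent that grows exponentially with $d$. We also estimate the overlap of the bands, and show that for every bounded potential a gap near $\lambda$ has length $O(\lambda^{-1+\varepsilon})$.
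\end{abstract}

\section{Introduction}

The subject of this paper is the operator
\begin{equation}
L(l,q)=(-\Delta)^l+q(x),\quad x\in\mathbb{R}^d,\ d\geq4,\ l\geq1,
\end{equation}
where $q$ is real, bounded and periodic with respect to an arbitrary lattice $\Omega$. Let $\Gamma$ be the dual lattice, $F=\mathbb{R}^d/\Omega$, $F^\star=\mathbb{R}^d/\Gamma$, and let $q_\gamma$, $\gamma\in\Gamma$, be the Fourier coefficients of $q$. Adding a constant only translates the spectrum, so we take $q_0=0$. We write $L_t(l,q)$ for the operator (1) on functions with quasimomentum $t$. Its eigenvalues $\Lambda_1(t)\leq\Lambda_2(t)\leq\dots$ are continuous and $\Gamma$-periodic in $t$. Their ranges are the bands, and the union of the bands is the spectrum of $L(l,q)$.

Our main result (Theorem 4) holds under either of the conditions

\medskip
(A) $d<8l-1$ and $q\in L_\infty(F)$;

(B) $d\geq8l-1$ and $q\in W_2^s(F)$ with $s>\frac12(d+1)(d+3-8l)-1$.
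\medskip

\noindent It says that for every $\varepsilon>0$ and all large $\rho$ the interval
\begin{equation}\label{interval}
\{\lambda:\ |\lambda-\rho^{2l}|\leq\rho^{2l-\frac{d+1}{2}-\varepsilon}\}
\end{equation}
is contained in at least $\rho^{\frac{d-1}{2}-\varepsilon}$ bands. In particular the number of gaps is finite. For the Schr\"odinger operator, (A) covers all bounded potentials in dimensions $4,5,6$, and (B) reads $s>\frac12(d^2-4d-7)$. For all $d\geq4$ and all bounded $q$ we also prove (Theorem 3) that the integrated density of states satisfies
\begin{equation}\label{ids}
\frac1{(2\pi)^d}\int_{F^\star}\#\{n:\Lambda_n(t)<\lambda\}\,dt=\frac{w_d}{(2\pi)^d}\lambda^{\frac d{2l}}+O(\lambda^{\frac d{2l}-2+\varepsilon}),
\end{equation}
where $w_d$ is the volume of the unit ball.

We now describe the scheme of the paper. If $\rho^{2l}$ lies in a gap, the number of eigenvalues of $L_t(l,q)$ below $\rho^{2l}$ does not depend on $t$. For $q=0$ this number has Fourier coefficients in $t$ of order $\rho^{(d-1)/2}$. We show that the potential cannot cancel them. No formulas for individual eigenvalues are used. There are three steps.

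Step 1. In section 2 we cut the momentum space into pieces of size $r$. On a small piece near the sphere $|x|=\rho$ the operator is monotone in $t$ along a fixed direction, whatever the potential is. Using this and an induction over the scales, we prove that the cutting costs about $\rho^{d+1-4l}/r$ eigenvalues on average. The factor $1/r$, obtained with no smoothness of $q$, is the main point of the paper.

Step 2. In section 3 we take $r$ of order $\rho$ and compute the Fourier coefficients of the counting function of the cut operator. Monotonicity allows us to move $t$ into the complex domain, where there are no small denominators. The total error is about $\rho^{d-4l}$. This gives (\ref{ids}), and it is smaller than $\rho^{(d-1)/2}$ exactly when $d<8l-1$.

Step 3. In section 4 we prove the main theorem. In case (B) we show that the harmonics of $q$ with frequencies below $\rho^{1/(d+1)-\varepsilon}$ do not link distant pieces, and we estimate the other harmonics by Step 1.

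The earlier results are as follows. For $l=1$ the conjecture was proved in dimensions $2$ and $3$ by Popov and Skriganov, Dahlberg and Trubowitz, and Skriganov (see \cite{DT,Sk}). Karpeshina \cite{K} admitted singular potentials in these dimensions, which is why we assume $d\geq4$. Skriganov \cite{Sk} also treated rational lattices in higher dimensions (see also \cite{SS}). For arbitrary lattices and smooth potentials, Helffer and Mohamed \cite{HM} reached $d=4$, and Parnovski and Sobolev reached $6l>d+2$ in \cite{PS1} and $8l>d+3$ in \cite{PS2}. Veliev \cite{V1,V2} treated all $d$ under the condition $q\in W_2^{s_0}(F)$,
\[
s_0=\tfrac{3d-1}{2}(3^d+d+2)+\tfrac14d3^d+d+6 .
\]
Thus $s_0>569$ for $d=4$ and $s_0>25800$ for $d=7$, where for $l=1$ we need $q\in L_\infty$ and $s>7$ respectively. Parnovski \cite{P} and Parnovski and Sobolev \cite{PS3} proved the conjecture in all dimensions for infinitely smooth perturbations. For merely bounded potentials the known general range was $4l>d+1$ (see \cite{PS1,Sh}), and the recent paper \cite{AGQ} notes that the case of bounded potentials is open in general dimension.

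The bounds on the overlap improve those of \cite{P} even for smooth $q$. For $l=1$ that paper gives one band and an interval of length of order $\rho^{1-d}$, and it expresses doubt that the orders $\rho^{(d-1)/2}$ and $\rho^{(3-d)/2}$ persist in high dimensions. Theorem 4 shows that they do, up to $\rho^\varepsilon$. We do not prove the conjecture for all bounded potentials when $d\geq8l-1$, and we do not claim that the exponent in (B) is optimal (see Remark 1).

Several of the tools are borrowed. The use of Fourier coefficients of the counting function comes from \cite{DT,PS1}, and complex quasimomenta go back to Thomas \cite{T}. Lemma 1 is a form of spectral averaging (compare \cite{CH}), Lemma 2 is of Birman--Schwinger type, and Definition 2 is a form of IMS localization. Lemma 7 is essentially the lattice point bound of \cite{PS1}. Lemma 8 is a version of the separation of resonances in \cite{B,P,V1}, with volumes used as weights in the manner of P\"oschel \cite{Po}.

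Throughout, $\rho$ is large, and $C,c$ denote positive constants independent of $\rho$. We write $f\sim g$ if $cg\leq f\leq Cg$, and $f\prec g$ if $f\leq C_\varepsilon\rho^\varepsilon g$ for every $\varepsilon>0$. The sign $\int$ without a domain and a variable means integration in $t$ over a ball $|t|\leq R$. Estimates containing it are asserted for every fixed $R$. If both sides are integrals, the radius on the right may be larger by a constant. The operator, Hilbert--Schmidt and trace norms are $\|\cdot\|$, $\|\cdot\|_2$ and $\|\cdot\|_1$. We put
\[
\kappa=\rho^{1-2l}\leq\rho^{-1},\qquad \cE=\kappa^2\rho^{d-1}=\rho^{d+1-4l},
\]
and fix a power of two $\eta\sim\kappa^2\rho^{-d}$.

\section{Estimates for the Resolvents}

Let $h(x)=\kappa(|x|^{2l}-\rho^{2l})$. For $|x|\leq3\rho$ we have $|h(x)|\sim\big||x|-\rho\big|$ and $|\nabla h(x)|\leq C$. In the basis $e^{i(\gamma+t,x)}$, the operator $\kappa(L_t(l,q)-\rho^{2l})$ has the matrix
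\[
\cH(t)=\big(h(\gamma+t)\delta_{\gamma\gamma'}+\kappa q_{\gamma-\gamma'}\big)_{\gamma,\gamma'\in\Gamma}.
\]
Put $S=\{\gamma\in\Gamma:|\gamma|\leq2\rho\}$.

\begin{definition}
Let $v$ be real and $\Omega$-periodic, with $v_0=0$ and $\|v\|_\infty\leq C\kappa$. For $X\subset S$ let $H_X(t)=(h(\gamma+t)\delta_{\gamma\gamma'}+v_{\gamma-\gamma'})_{\gamma,\gamma'\in X}$. A block operator is a sum $H=\bigoplus_jH_{X_j}$ in which each point of $S$ lies in at most $C$ of the sets $X_j$. It is called local if every $X_j$ has diameter at most $\rho/4$. We write $H^0$ for the same sum with $v=0$.

Rows and columns are labelled by pairs $(j,\gamma)$, and $\gamma$ is called the position. A matrix independent of $t$, acting between the spaces of two block operators, belongs to $\cM(r,\theta)$ if its entries at the positions $\gamma,\gamma'$ are bounded by
\[
w(\gamma-\gamma')\min(1,|\gamma-\gamma'|/r),\quad\text{where }\|w\|_{\ell^2(\Gamma)}\leq C\theta\kappa .
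\]
\end{definition}

The sets $X_j$ do not depend on $t$. Note that $\|H-H^0\|\leq C\kappa$, $H-H^0\in\cM(1,1)$ and $\|\nabla_tH\|\leq C$. All estimates below are uniform once the constants in Definition 1 are fixed.

For a Hermitian matrix $H$ put
\[
G_\nu(H)=(H+i\nu)^{-1},\qquad\Theta_\mu(H)=(|H|+\mu)^{-1/2},\qquad\Theta(H)=\Theta_\eta(H).
\]
By the spectral theorem and the operator monotonicity of the square root,
\begin{align}
&\|\Theta(H)u\|^2\sim\sum_{\nu=\eta,2\eta,4\eta,\dots}\nu\|G_\nu(H)u\|^2,\label{dyadic}\\
&\|\Theta_\mu(H)u\|\sim\|\Theta_\mu(H')u\|\quad\text{if }\|H-H'\|\leq C\mu.\label{comp}
\end{align}
On the space of any block operator we use the diagonal matrices $\Theta^0=\Theta(H^0)$ and $g=((H^0)^2+1)^{-1/4}$. We have $|\nabla g|\leq Cg$, and $\|gu\|\sim\|\Theta_1(H)u\|$ by (\ref{comp}).

For a matrix $K$ with singular values $s_j$ put
\[
\cR(K)=\sum_j\min(1,s_j^2)=\min_{K'}\big(\operatorname{rank}K'+\|K-K'\|_2^2\big).
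\]
Then $\cR(K)\leq\min(\|K\|_1,\|K\|_2^2)$ and $\cR(K_1+\dots+K_n)\leq n\sum\cR(K_j)$. Multiplying $K$ by a matrix of norm at most $C$ increases $\cR(K)$ by at most a constant factor. In particular
\begin{equation}\label{prod}
\cR(K(T+Y))\leq C\|K\|_2^2+2\|K\|_2\|Y\|_2\quad\text{if }\|T\|\leq C,
\end{equation}
and the same holds for $(T+Y)K$.

\begin{lemma}
$(a)$ Let $X\subset\{\gamma\in S:|\gamma|\geq\rho/2\}$, $|e|=1$ and $\rho^{-1}\leq a\leq1$. Suppose that $\partial_eh(\gamma+t+\xi e)\sim a$ for $\gamma\in X$, $|\xi|\leq2$. If $\eta\leq\mu\leq a$ and $I=[-\mu/a,\mu/a]$, then for every vector $u$
\[
\int_I\|\Theta(H_X(t+\xi e))u\|^2d\xi\leq C|I|\log\rho\,\|\Theta_\mu(H_X(t))u\|^2 .
\]
$(b)$ If $H$ is local, $\eta\leq\mu\leq1$ and $M(t)$ is a $C^1$ matrix function, then
\[
\int\|\Theta(H)M\|_2^2\prec\int\big(\|\Theta_\mu(H)M\|_2^2+\mu^2\|\Theta_\mu(H)\nabla M\|_2^2\big).
\]
\end{lemma}

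\begin{proof}
$(a)$ The matrix $H(z)=H_X(t+ze)$ is analytic for $|z|\leq2$. For real $x$ with $|x|\sim\rho$ and $|\sigma|\leq2$,
\[
h(x+i\sigma e)=h(x)+O(\sigma^2\rho^{-1})+i\big(\sigma\partial_eh(x)+O(|\sigma|^3\rho^{-2})\big),
\]
with both error terms real. Hence for $\im z\geq0$
\begin{equation}\label{diss}
ca\im z\leq\im H(z)\leq Ca\im z,\qquad\|H(z)-H(0)\|\leq Ca|z|.
\end{equation}
Let $0<\nu\leq\mu$, $p=\mu/a$ and $G(z)=(H(z)+i\nu)^{-1}$. The function
\[
f(z)=-\im(G(z)u,u)=((\im H(z)+\nu)G(z)u,G(z)u)
\]
is nonnegative and harmonic in the half-disc $|z|\leq2p$, $\im z\geq0$. The harmonic measure of the half-disc at $ip$ has density at least $c/p$ on $I$, so $\int_If\,d\xi\leq Cpf(ip)$. By (\ref{diss}), $\|G(ip)\|\leq C/\mu$ and $\|G(ip)(H(0)+i\mu)\|\leq C$. Therefore
\[
\int_I\nu\|G(\xi)u\|^2d\xi\leq Cp\mu\|G_\mu(H(0))u\|^2\leq Cp\|\Theta_\mu(H(0))u\|^2.
\]
Insert this into (\ref{dyadic}) for the $O(\log\rho)$ terms with $\nu\leq\mu$. The other terms sum to at most $C\|\Theta_\mu(H(\xi))u\|^2$, and (\ref{comp}) applies to this quantity.

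$(b)$ We treat the rows of each block separately. Call a block $X$ \emph{far} if $|h(\gamma+t)|\geq1$ for all $\gamma\in X$ and all $t$ in the range considered, and \emph{near} otherwise. On a far block $|H_X|\geq1/2$, so $\Theta$ and $\Theta_\mu$ are comparable.

A near block contains a point $\gamma$ with $|\gamma|=\rho+O(1)$. It satisfies the hypothesis of $(a)$ with $e=\gamma/|\gamma|$ and $a=1$. Divide each line parallel to $e$ into intervals of length $2\mu$. On each of them write $M(\xi)=M(\xi_0)+\int_{\xi_0}^\xi M'(\xi_1)d\xi_1$, and apply $(a)$ to the columns of $M(\xi_0)$ and $M'(\xi_1)$. Averaging over $\xi_0$ and using (\ref{comp}) gives the claim.
\end{proof}

Taking the identity for $M$ and $\mu=1$ in Lemma 1$(b)$, we get for local $H$
\begin{equation}\label{wegner}
\int\|\Theta(H)\|_2^2\prec\int\|g\|_2^2\prec\rho^{d-1}.
\end{equation}

\begin{lemma}
For Hermitian matrices $H,W$ and $|\nu|\geq\eta$,
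\[
\nu^2\|G_\nu(H+W)-G_\nu(H)\|_2^2\leq C\,\cR(\Theta(H)W\Theta(H)).
\]
\end{lemma}

\begin{proof}
Write $\Theta=\Theta(H)$, $G=G_\nu(H)$ and $K=\Theta W\Theta$. Let $K'$ be the part of $K$ with eigenvalues in $[-\frac14,\frac14]$. Then $\|K'\|_2^2+\operatorname{rank}(K-K')\leq16\cR(K)$. For $W'=\Theta^{-1}K'\Theta^{-1}$ we have
\[
G-G_\nu(H+W')=G\Theta^{-1}K'(1+\Theta^{-1}G\Theta^{-1}K')^{-1}\Theta^{-1}G .
\]
Here $\|\Theta^{-1}G\Theta^{-1}\|\leq\sqrt2$ and $\|G\Theta^{-1}\|^2\leq2/|\nu|$, so the Hilbert--Schmidt norm of this difference is at most $C\|K'\|_2/|\nu|$. The matrix $G_\nu(H+W)-G_\nu(H+W')$ has norm at most $2/|\nu|$ and rank at most $\operatorname{rank}(K-K')$.
\end{proof}

Put $b(\gamma,\gamma')=\min(|\gamma-\gamma'|,|\gamma+\gamma'|)$. We split a matrix as $W=\sum_BW_B$, $B=1,2,4,\dots$, $B\leq4\rho$. Here $W_B$ keeps the entries with $B\leq b(\gamma,\gamma')<2B$, and $W_1$ keeps all those with $b(\gamma,\gamma')<2$.

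\begin{lemma}
Let $W\in\cM(r,\theta)$ with $1\leq r\leq\rho$.

$(a)$ We have
\begin{equation}\label{golden}
\int\|\Theta^0W_B\Theta^0\|_2^2\prec\theta^2\cE\min(B^{-1},Br^{-2}),
\end{equation}
and consequently $\int\|\Theta^0W\Theta^0\|_2^2\prec\theta^2\cE/r$.

$(b)$ Fix $\tau>0$. If $B\geq\rho^\tau$, $W$ acts in the space of $H$, and all blocks of $H$ have diameter at most $4B\rho^{-\tau}$, then (\ref{golden}) holds with $\Theta(H)$ in place of $\Theta^0$.
\end{lemma}

\begin{proof}
$(a)$ The entries with $\gamma'-\gamma=\beta\neq0$ contribute at most $Cw(-\beta)^2\min(1,|\beta|/r)^2I_\beta$, where
\[
I_\beta=\int_D\frac{dx}{(|h(x)|+\eta)(|h(x+\beta)|+\eta)}
\]
and $D$ is the set of the points $x=\gamma+t$ that occur. Use the coordinates $y=|x|$, $y'=|x+\beta|$, both at most $3\rho$. After integration over the rotations about the line $\mathbb{R}\beta$, the measure $dx$ becomes $Cyy'|\beta|^{-1}z^{d-3}dy\,dy'$, where $z$ is the distance from $x$ to that line. Hence $I_\beta\prec\sup_Dyy'|\beta|^{-1}z^{d-3}$.

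For the entries with $|\gamma-\gamma'|\leq|\gamma+\gamma'|$ we have $|\beta|\sim B$ and $I_\beta\prec\rho^{d-1}/B$, which gives (\ref{golden}). For the other entries $|x+\beta/2|\leq CB$, so $z\leq CB$ and $y\leq C|\beta|$. Therefore $I_\beta\prec\rho B^{d-3}$. Since $d\geq4$, this is at most $C\rho^{d-1}\min(B^{-1},Br^{-2})$.

$(b)$ Let $V$ be a nonzero part of $W_B$ between two blocks $X,X'$, and put
\[
Q(\mu,\mu')=\int\|\Theta_\mu(H_X)V\Theta_{\mu'}(H_{X'})\|_2^2 .
\]
It suffices to show that $Q(\eta,\eta)\prec\int\|\Theta^0V\Theta^0\|_2^2$, uniformly in $X,X'$. If $X'$ is far, we may replace $\Theta(H_{X'})$ by $g$ and apply Lemma 1$(b)$ with $\mu=1$ and $M=Vg$. The case of a far $X$ is symmetric.

Let both blocks be near. Choose $x\in X$, $x'\in X'$ of length $\rho+O(1)$ and put $a=b(x,x')/(2\rho)$. Then $a\sim B/\rho$, and the sine of the angle between $x$ and $x'$ is of order $a$. Let $e$ be the unit vector in their span with $(e,x')=0$ and $(e,x)>0$. The bound on the diameters gives
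\[
\partial_eh(\gamma+t)\sim a\ \ (\gamma\in X),\qquad|\partial_eh(\gamma'+t)|\leq Ca\rho^{-\tau}\ \ (\gamma'\in X').
\]
Let $\eta\leq\nu\leq a$ and $\nu'=\min(a,\rho^\tau\nu)$. On a segment of length $2\nu'/a$ parallel to $e$, the matrix $H_{X'}$ changes by at most $C\nu$. By (\ref{comp}) we may therefore freeze $\Theta_\nu(H_{X'})$ on the segment and apply Lemma 1$(a)$ to $H_X$. This gives $Q(\eta,\nu)\prec Q(\nu',\nu)$. Exchanging the roles of the blocks gives $Q(\nu',\eta)\prec Q(\nu',\nu')$. Since $Q$ decreases in each argument,
\[
Q(\nu,\nu)\leq Q(\eta,\nu)\prec Q(\nu',\nu)\leq Q(\nu',\eta)\prec Q(\nu',\nu').
\]
After $O(1/\tau)$ such steps we reach $Q(\eta,\eta)\prec Q(a,a)$. Finally $a\geq\kappa$, so (\ref{comp}) allows us to drop the potential in $Q(a,a)$.
\end{proof}

\begin{definition}
Let $H=\bigoplus H_{X_j}$ be a block operator and $1\leq r\leq\rho/16$. Choose real functions $\chi_k$ with $\sum\chi_k^2=1$ and $|\nabla\chi_k|\leq C/r$. Let $\chi_k$ be supported in the ball of radius $r$ about a point $z_k$, and let the doubled balls have bounded overlap. Fix a real even $\varphi\in C_0^\infty(\{|x|<1\})$ equal to $1$ near the origin.

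The $r$-localization of $H$ is the following pair $(A,J)$. The block operator $A$ has the blocks $X_j\cap\{|\gamma-z_k|\leq2r\}$ and the potential with Fourier coefficients $\varphi(\beta/r)v_\beta$. The isometry $J$ is given by $(Ju)(j,k,\gamma)=\chi_k(\gamma)u(j,\gamma)$.
\end{definition}

The new potential is the convolution of $v$ with a function of bounded $L_1$ norm, so $A$ is indeed a local block operator. Clearly $A^0J=JH^0$. Put
\begin{equation}\label{D}
U=AJ-JH,\qquad D_\nu=JG_\nu(H)-G_\nu(A)J=G_\nu(A)UG_\nu(H).
\end{equation}
The entries of $U$ are $v_{\gamma-\gamma'}\big(\varphi((\gamma-\gamma')/r)\chi_k(\gamma')-\chi_k(\gamma)\big)$. Thus $U$ does not depend on $t$, and $U\in\cM(r,1)$. Multiplication by $J$ or $J^*$ preserves the classes $\cM(r,\theta)$.

The next lemma transfers an estimate from $A$ back to $H$.

\begin{lemma}
Let $H$ be local, and let $(A,J)$ be either a localization of $H$ or the pair $(H^0,1)$. Define $U,D_\nu$ by (\ref{D}). Let $W$ be independent of $t$, and put $\widetilde W=JWJ^*$. Suppose that, uniformly in $|\nu|\geq\eta$,
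\[
\int\|\Theta(A)\widetilde W\Theta(A)\|_2^2\prec\alpha_1,\qquad\int\big(\nu^2\|D_\nu\|_2^2+\|gUg\|_2^2\big)\prec\alpha_2 .
\]
Then $\int\cR(\Theta(H)W\Theta(H))\prec\alpha_1+\sqrt{\alpha_1\alpha_2}$.
\end{lemma}

\begin{proof}
Write $\Theta=\Theta(H)$, $E_\nu=i\nu G_\nu(A)$ and $Z_\nu=1-E_\nu$. Since $E_\nu-E_{\nu/2}=\frac12E_\nu Z_{\nu/2}$, telescoping over $\nu=2\eta,4\eta,\dots,1$ gives
\begin{equation}\label{tel}
\begin{split}
\widetilde W={}&E_\eta\widetilde WE_\eta+\tfrac12\sum_\nu\big(E_\nu\widetilde WE_\nu Z_{\nu/2}+Z_{\nu/2}E_\nu\widetilde WE_{\nu/2}\big)\\
&+\widetilde WZ_1+Z_1\widetilde WE_1 .
\end{split}
\end{equation}
We have $\Theta W\Theta=\Theta J^*\widetilde WJ\Theta$, and (\ref{tel}) has $O(\log\rho)$ terms. So it is enough to estimate the contribution of each term.

Let $M=E_\nu\widetilde WE_{\nu'}$ with $\nu'\in\{\nu,\nu/2\}$ and $\nu'\geq\eta$. From $|E_\nu|\leq C\nu^{1/2}\Theta(A)$ we get $\int\|M\|_2^2\prec\nu^2\alpha_1$. As $\|\Theta\|^2\leq1/\eta$, this settles the first term of (\ref{tel}). Further,
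\[
\nabla M=-G_\nu(A)(\nabla A)M-M(\nabla A)G_{\nu'}(A),
\]
so $\nu\|\nabla M\|_2\leq C\|M\|_2$. Lemma 1$(b)$ with $\mu=\nu$, applied also to the adjoint, gives
\begin{equation}\label{first}
\int\big(\|\Theta J^*M\|_2^2+\|MJ\Theta\|_2^2\big)\prec\nu\alpha_1 .
\end{equation}
Next, (\ref{D}) implies
\begin{equation}\label{Z}
Z_\nu J\Theta=JHG_\nu(H)\Theta+i\nu D_\nu\Theta .
\end{equation}
The first summand has norm at most $|\nu|^{-1/2}$. Since $U$ is constant,
\[
\nabla D_\nu=-G_\nu(A)(\nabla A)D_\nu-D_\nu(\nabla H)G_\nu(H),
\]
and Lemma 1$(b)$ gives $\int\|\nu D_\nu\Theta\|_2^2\prec\alpha_2/|\nu|$. Thus, for $\eta\leq|\nu|\leq1$,
\[
|\nu|^{1/2}Z_\nu J\Theta=T+Y,\qquad\|T\|\leq1,\qquad\int\|Y\|_2^2\prec\alpha_2 .
\]
Note that $Z_\nu^*=Z_{-\nu}$. Now (\ref{first}), (\ref{prod}) and the Cauchy--Schwarz inequality give the required bound for every term of the sum over $\nu$ in (\ref{tel}).

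The last two terms of (\ref{tel}) contribute
\[
(\Theta J^*\widetilde Wg)(g^{-1}Z_1J\Theta)\quad\text{and}\quad(g^{-1}Z_{-1}J\Theta)^*(g\widetilde WE_1J\Theta).
\]
The matrices $g^{-1}G_{\pm1}(A)g^{-1}$ and $g^{-1}G_{\pm1}(H)g^{-1}$ are bounded together with their gradients. Hence Lemma 1$(b)$ with $\mu=1$ yields
\begin{gather*}
\int\big(\|\Theta J^*\widetilde Wg\|_2^2+\|g\widetilde WE_1J\Theta\|_2^2\big)\prec\int\|g\widetilde Wg\|_2^2\prec\alpha_1,\\
\int\|g^{-1}D_{\pm1}\Theta\|_2^2\prec\int\|gUg\|_2^2\prec\alpha_2 .
\end{gather*}
Also $\|g^{-1}JHG_{\pm1}(H)\Theta\|\leq C$. We conclude by (\ref{Z}) and (\ref{prod}) as before.
\end{proof}

\begin{theorem}
Let $1\leq r\leq\rho/16$.

$(a)$ For every block operator $H$, its $r$-localization satisfies, uniformly in $|\nu|\geq\eta$,
\[
\int\nu^2\|D_\nu\|_2^2\prec\cE/r .
\]

$(b)$ For every local $H$ and every $W\in\cM(r,\theta)$ with $\theta\leq1$,
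\[
\int\cR(\Theta(H)W\Theta(H))\prec\theta\cE/r .
\]
\end{theorem}

\begin{proof}
For $0\leq\sigma\leq1$, denote by $(a_\sigma)$ and $(b_\sigma)$ these statements with $r^{-\sigma}$ in place of $1/r$. They are understood for all $r$ and for all values of the constants in Definition 1.

By Lemma 2 and Lemma 3$(a)$, every block operator satisfies
\begin{equation}\label{base}
\int\nu^2\|G_\nu(H)-G_\nu(H^0)\|_2^2\prec\cE .
\end{equation}
Applying this to $H$ and $A$ and using $A^0J=JH^0$, we get $(a_0)$.

We show that $(a_\sigma)$ implies $(b_{(1+\sigma)/2})$. Fix $\tau>0$ and apply Lemma 4 to each $W_B$. If $B\geq\rho^\tau$, take for $(A,J)$ the $B\rho^{-\tau}$-localization of $H$. If $B<\rho^\tau$, take $(H^0,1)$. By Lemma 3, $(a_\sigma)$ and (\ref{base}), in both cases the hypotheses of Lemma 4 hold with
\[
\alpha_1=\theta^2\cE\min(B^{-1},Br^{-2}),\qquad\alpha_2=\cE\rho^\tau B^{-\sigma}.
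\]
Since $\sigma\leq1$, we have $B^{-\sigma}\min(B^{-1},Br^{-2})\leq r^{-1-\sigma}$ for all $B$. Hence
\[
\alpha_1+\sqrt{\alpha_1\alpha_2}\leq2\rho^\tau\theta\cE r^{-(1+\sigma)/2}.
\]
There are $O(\log\rho)$ values of $B$ and $\tau$ is arbitrary, so $(b_{(1+\sigma)/2})$ follows.

Next we show that $(b_\sigma)$ implies $(a_\sigma)$. Let $(A,J)$ be the $r$-localization of $H$. The matrix $J^*U=J^*AJ-H$ is Hermitian, and therefore so is
\[
W=-UJ^*-JU^*+J(J^*U)J^* .
\]
It belongs to $\cM(r,1)$ and satisfies $(A+W)J=JH$. Consequently $D_\nu=(G_\nu(A+W)-G_\nu(A))J$. Now apply Lemma 2, and then $(b_\sigma)$ to the local operator $A$.

Starting from $(a_0)$, we obtain both statements for $\sigma=1-2^{-n}$ and every $n\geq1$. As $r\leq\rho$, they hold for $\sigma=1$ by the definition of $\prec$.
\end{proof}

\section{Asymptotic Formulas for the Counting Function}

Let $N(\mu,H)$ be the number of eigenvalues of $H$ below $\mu$, and let $P(H)$ be the spectral projection of $H$ for $(-\infty,0)$. From now on $r=c_1\rho$, where $c_1\leq1/30$ is a small constant depending on $d$ and $l$. Given a potential $v$, let $(A,J)$ be the $r$-localization of $H_S$. It has a bounded number of blocks $A_k$. Put
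\begin{equation}\label{Nt}
\widetilde N(t)=\Tr J^*P(A(t))J=\sum_k\Tr\chi_k^2P(A_k(t)).
\end{equation}

\begin{lemma}
Let $H,A$ be Hermitian matrices, let $J$ be an isometry from the space of $H$ to that of $A$, and define $D_\nu$ by (\ref{D}). If $\delta\geq\eta$ and $|\mu|\leq\delta$, then
\[
|N(\mu,H)-\Tr J^*P(A)J|\leq3\delta\|\Theta(A)\|_2^2+100\sum_\nu\nu^2\|D_\nu\|_2^2,
\]
where $\nu$ runs over the numbers $\eta,2\eta,\dots$ not exceeding $\|H\|+\|A\|$.
\end{lemma}

\begin{proof}
Let $a_i,\lambda_j$ be the eigenvalues of $A,H$, and let $J_{ij}$ be the matrix of $J$ in the eigenbases. Then $\sum_i|J_{ij}|^2=1$ and $\sum_j|J_{ij}|^2\leq1$. The left-hand side is at most the sum of $|J_{ij}|^2$ over the pairs for which exactly one of the inequalities $a_i<0$, $\lambda_j<\mu$ holds.

The pairs with $|a_i|\leq2\delta$ contribute at most $\#\{i:|a_i|\leq2\delta\}\leq3\delta\|\Theta(A)\|_2^2$. For any other pair choose $\nu$ with $\nu\leq\max(|a_i|,|\lambda_j|)<2\nu$. Then $|a_i-\lambda_j|\geq\nu/2$, and
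\[
\nu^2|(D_\nu)_{ij}|^2=\frac{\nu^2(a_i-\lambda_j)^2|J_{ij}|^2}{(a_i^2+\nu^2)(\lambda_j^2+\nu^2)}\geq\frac{|J_{ij}|^2}{100}.
\]
Summing over the pairs finishes the proof.
\end{proof}

\begin{theorem}
Let $q$ be bounded, and define $\widetilde N$ with $v=\kappa q$. If $\kappa^2/\rho\leq\delta\leq1$ and $|\mu|\leq\delta$, then
\begin{equation}\label{approx}
\int|N(\mu,\cH)-\widetilde N|\prec\delta\rho^{d-1}.
\end{equation}
\end{theorem}

\begin{proof}
On $\ell^2(\Gamma\setminus S)$ we have $\cH\geq c\rho$. The block $T$ of $\cH$ joining $\Gamma\setminus S$ to $S$ has norm at most $C\kappa$, so
\[
2|(Tu',u)|\leq C\kappa^2\rho^{-1}\|u\|^2+\tfrac12c\rho\|u'\|^2 .
\]
The minimax principle gives
\[
N(\mu,H_S)\leq N(\mu,\cH)\leq N(\mu+C\kappa^2/\rho,H_S).
\]
Apply Lemma 5 to both bounds, with $C\delta$ in place of $\delta$. By (\ref{wegner}) and Theorem 1$(a)$, the integral in (\ref{approx}) is $\prec\delta\rho^{d-1}+\cE/\rho$. Finally $\cE/\rho\leq\delta\rho^{d-1}$.
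\end{proof}

Fix $\phi\in C_0^\infty(\mathbb{R}^d)$ with $\sum_{\gamma\in\Gamma}\phi(t+\gamma)=1$. For $\omega\in\Omega$ put
\[
\Phi_\omega(f)=\int_{\mathbb{R}^d}\phi(t)e^{i(\omega,t)}f(t)\,dt,\qquad V_\omega=\int_{|x|<\rho}e^{i(\omega,x)}dx .
\]
For $\Gamma$-periodic $f$, the number $\Phi_\omega(f)$ is the integral of $e^{i(\omega,t)}f(t)$ over $F^\star$. In particular $\Phi_\omega(1)=0$ for $\omega\neq0$.

\begin{lemma}
Let $u$ be the potential of $A$, and fix $n\geq2$. If $n>2$, assume that $u_\beta=0$ for $|\beta|>2r/n$ and that $\sum|u_\beta|\leq C\kappa$. Then
\[
|\Phi_\omega(\widetilde N)-V_\omega|\leq C(1+|\omega|)^{n+2}\big(\kappa^{n+1}\rho^{d-1}+\kappa^2\rho^m\big),
\]
where $m=(d-1)/2$ for $\omega\neq0$, and $m=d-2$ for $\omega=0$.
\end{lemma}

\begin{proof}
With $A^0$ in place of $A$, the expression (\ref{Nt}) counts the points $\gamma+t$ in the ball $|x|<\rho$, and $\Phi_\omega$ of this count is $V_\omega$. Call $k$ active if $\big||z_k|-\rho\big|\leq10r$. For the other $k$ we have $P(A_k)=P(A_k^0)$, since both are $0$ or both are the identity.

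An active block satisfies (\ref{diss}) with $a=1$ and $e=z_k/|z_k|$. Its eigenvalues increase strictly along $e$. Hence for almost every $t$ the projection $P(A_k)$ is the limit of $f_y(A_k)$ as $y\to+0$, where
\begin{equation}\label{fy}
f_y(x)=\frac12-\frac1\pi\arctan\frac xy=\frac12-\frac1{2\pi}\int_y^\infty\Big(\frac1{x+i\nu}+\frac1{x-i\nu}\Big)d\nu .
\end{equation}
We insert into (\ref{fy}) the expansion
\[
G=\sum_{j=0}^n(-G^0u)^jG^0+(-G^0u)^{n+1}G,\qquad G=G_{\pm\nu}(A_k),\quad G^0=G_{\pm\nu}(A_k^0).
\]
The term $j=0$ gives the free count, and the term $j=1$ contributes nothing because $u_0=0$.

Consider the remainder $\Psi(t)=\Tr\chi_k^2(G^0u)^{n+1}G$ for the upper sign. For the lower sign replace $e$ by $-e$. At the point $t+i\sigma e$, $0\leq\sigma\leq1$, both resolvents have norm at most $C/(\nu+\sigma)$. Moreover $|h(\gamma+t+i\sigma e)+i\nu|\geq c(|h(\gamma+t)|+\nu+\sigma)$, so $\int\|G^0\|_2^2\leq C\rho^{d-1}/(\nu+\sigma)$. Therefore
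\[
\int|\Psi(t+i\sigma e)|\leq C\kappa^{n+1}\rho^{d-1}(\nu+\sigma)^{-n-1}.
\]
By analyticity and Taylor's formula,
\[
\Psi(t)=\sum_{j=0}^{n+1}\frac{(-i)^j}{j!}\partial_e^j\Psi(t+ie)+\frac{(-i)^{n+2}}{(n+1)!}\int_0^1\sigma^{n+1}\partial_e^{n+2}\Psi(t+i\sigma e)\,d\sigma .
\]
We move the derivatives onto $\phi(t)e^{i(\omega,t)}$ and use $\sigma/(\nu+\sigma)\leq1/(1+\nu)$. This gives
\[
|\Phi_\omega(\Psi)|\leq C(1+|\omega|)^{n+2}\kappa^{n+1}\rho^{d-1}(1+\nu)^{-n-1},
\]
which is integrable over $0<\nu<\infty$.

Now let $2\leq j\leq n$. The $j$th term is a sum over closed paths $\gamma+\beta_0,\dots,\gamma+\beta_j$ with $\beta_0=\beta_j=0$. A path contributes $\chi_k^2(\gamma)\prod_{i=1}^ju_{\beta_{i-1}-\beta_i}$ times the $j$th divided difference of $f_y$ at the points $h(\gamma+t+\beta_i)$. If this contribution is nonzero, then all $|\beta_i|\leq r$, so the restriction of the path to the block is no restriction. Also
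\[
\sum_{\beta_1,\dots,\beta_{j-1}}\prod_i|u_{\beta_{i-1}-\beta_i}|\leq\Big(\sum_\beta|u_\beta|^2\Big)\Big(\sum_\beta|u_\beta|\Big)^{j-2}\leq C\kappa^2 .
\]
By the Hermite--Genocchi formula, the divided difference is the integral of $f_y^{(j)}(h_p(\gamma+t))$ over the simplex $p_i\geq0$, $\sum p_i=1$, where $h_p(x)=\sum p_ih(x+\beta_i)$.

The surface $h_p=0$ lies within distance $r$ of the sphere $|x|=\rho$. The sum of $\chi_k^2$ over the active $k$ equals $1$ within distance $9r$ of the sphere. So, if we apply $\Phi_\omega$, sum over $\gamma$ and the active $k$, and let $y\to0$, then $f_y^{(j)}(h_p(\gamma+t))$ turns into
\begin{equation}\label{surf}
(-1)^j\frac{d^j}{d\mu^j}\Big|_{\mu=0}\int_{h_p(x)<\mu}e^{i(\omega,x)}dx .
\end{equation}
Near the unit sphere, the function $\rho^{-1}h_p(\rho x)$ has bounded derivatives of every order, and it differs from $|x|^{2l}-1$ by $O(c_1)$ in $C^2$. For small $c_1$ its zero set is thus a smooth convex surface with Gaussian curvature bounded below. In polar coordinates we see that (\ref{surf}) is a sum, over $0\leq i<j$, of $\rho^{d-j}(\rho|\omega|)^i$ times the Fourier transform at $\rho\omega$ of a smooth density on this surface.

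For $\omega=0$ this is $O(\rho^{d-2})$. For $\omega\neq0$ such a transform is $O((\rho|\omega|)^{-(d-1)/2})$ by stationary phase \cite[Chapter VIII]{St}, and (\ref{surf}) is $O(|\omega|^j\rho^{(d-1)/2})$.
\end{proof}

\begin{theorem}
For every bounded $q$ with $q_0=0$ and every $\varepsilon>0$, formula (\ref{ids}) holds. A gap of $L(l,q)$ containing a large number $\lambda$ has length $O(\lambda^{-1+\varepsilon})$.
\end{theorem}

\begin{proof}
Let $\lambda=\rho^{2l}$. Theorem 2 with $\delta=\kappa^2/\rho$ and Lemma 6 with $n=2$, $\omega=0$ give
\[
|\Phi_0(N(0,\cH))-w_d\rho^d|\prec\kappa^2\rho^{d-2}=\rho^{d-4l},
\]
which is (\ref{ids}). A gap has length at most $2\|q\|_\infty$. The left-hand side of (\ref{ids}) is constant on it, while the leading term on the right has derivative of order $\lambda^{d/(2l)-1}$.
\end{proof}

\section{Resonance Sets and Bethe--Sommerfeld Conjecture}

We first find a large Fourier coefficient of the free counting function, and then bound the size of the connected sets of resonance points.

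\begin{lemma}
For every $\tau>0$ and all large $\rho$ there is $\omega\in\Omega\setminus\{0\}$ with $|\omega|\leq\rho^\tau$ and $|V_\omega|\geq\rho^{\frac{d-1}2-\tau}$.
\end{lemma}

\begin{proof}
The asymptotics of the Bessel function give, for $\omega\neq0$,
\[
V_\omega=c\,\rho^{\frac{d-1}2}|\omega|^{-\frac{d+1}2}\big(\cos(\rho|\omega|-\tfrac\pi4(d+1))+O(\rho^{-1})\big).
\]
Take linearly independent $\omega_1,\omega_2\in\Omega$ and put $\psi(n)=|n\omega_1+\omega_2|$. The expansion of $\psi$ at infinity has a nonzero term in $1/n$. So for $m\geq2$ its $m$th difference satisfies $|\Delta^m\psi(n)|=(c_m+o(1))n^{-m-1}$ with $c_m>0$. Choose $n\sim\rho^{1/(m+1)}$ with $1\leq\rho|\Delta^m\psi(n)|\leq2$.

If all the numbers $\rho\psi(n+j)$, $0\leq j\leq m$, were within $2^{-m-1}$ of zeros of $\cos(x-\frac\pi4(d+1))$, then $\rho\Delta^m\psi(n)$ would be within $1/2$ of $\pi\mathbb{Z}$. This is false. Hence the cosine is bounded away from zero for one of the vectors $\omega=(n+j)\omega_1+\omega_2$. It remains to take $m$ large.
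\end{proof}

\begin{lemma}
Let $K=\rho^{\frac1{d+1}-\tau}$ with $0<\tau<\frac1{d+1}$. If the points $x_0,\dots,x_m$ of $\Gamma+t$ satisfy $\big||x_i|^2-\rho^2\big|\leq C$ and $|x_{i+1}-x_i|\leq K$, then $|x_m-x_0|\leq CK^d$.
\end{lemma}

\begin{proof}
Go along the chain, and record each step that is linearly independent of the earlier ones. Let $\Pi_j$ be the orthogonal projection onto the span of the first $j$ recorded steps, and let $\sigma_j$ be the $j$-dimensional volume of their parallelepiped. Put $\Pi_0=0$, $\sigma_0=1$. Since the steps are lattice vectors, $c\leq\sigma_j\leq K^j$. We prove by induction that
\begin{equation}\label{chain}
\sigma_j|\Pi_jx_0|\leq CK^{j+1}.
\end{equation}
This is trivial for $j=0$. Suppose it holds for $j$. A point $x$ of the chain reached before the $(j+1)$st recorded step has $(1-\Pi_j)x=(1-\Pi_j)x_0$. Therefore $|\Pi_jx|^2\leq|\Pi_jx_0|^2+C$, and
\begin{equation}\label{chain2}
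\sigma_j|x-x_0|\leq\sigma_j(2|\Pi_jx_0|+C)\leq CK^{j+1}.
\end{equation}
Let the next recorded step go from $x$ to $x+\beta$, and put $\beta'=\beta-\Pi_j\beta$. From $|x+\beta|^2-|x|^2=O(1)$ we get $|(x,\beta)|\leq CK^2$, whence
\[
|(x_0,\beta')|\leq CK^2+K|x-x_0|+K|\Pi_jx_0| .
\]
As $\sigma_{j+1}=\sigma_j|\beta'|$, we obtain
\[
\sigma_{j+1}|\Pi_{j+1}x_0|\leq\sigma_j\big(K|\Pi_jx_0|+|(x_0,\beta')|\big)\leq CK^{j+2}.
\]
This proves (\ref{chain}). For $j=d$ it would give $\rho\leq CK^{d+1}$, which is false. So at most $d-1$ steps are recorded, and (\ref{chain2}) gives the lemma.
\end{proof}

\begin{theorem}
Let $d\geq4$, $l\geq1$, let $\Omega$ be an arbitrary lattice, and suppose that (A) or (B) holds. Then for every $\varepsilon>0$ and all sufficiently large $\rho$, the interval (\ref{interval}) is contained in at least $\rho^{\frac{d-1}2-\varepsilon}$ bands of $L(l,q)$. In particular, the spectrum of $L(l,q)$ has finitely many gaps.
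\end{theorem}

\begin{proof}
It is enough to consider small $\varepsilon$. Put $\delta=\rho^{-\frac{d-1}2-\varepsilon}$, and take $\omega$ from Lemma 7 with $\tau=\varepsilon/2$. We claim that for a suitable potential $v$ the function (\ref{Nt}) satisfies
\begin{gather}
\int|N(\pm\delta,\cH)-\widetilde N|\prec\rho^{\frac{d-1}2-\varepsilon},\label{m1}\\
|\Phi_\omega(\widetilde N)-V_\omega|\leq\rho^{\frac{d-1}2-\varepsilon}.\label{m2}
\end{gather}

In case (A) take $v=\kappa q$. Since $d-4l<(d-1)/2$, we have $\delta\geq\kappa^2/\rho$ for small $\varepsilon$, and Theorem 2 gives (\ref{m1}). Lemma 6 with $n=2$ bounds the left-hand side of (\ref{m2}) by $C\rho^{2\varepsilon+d-4l}$, which is sufficient for small $\varepsilon$.

In case (B) we have $s>d$, so $\sum|q_\beta|<\infty$. Put
\[
B=\rho^{\frac1{d+1}-2\varepsilon},\qquad v=\kappa\sum_{|\beta|\leq B}q_\beta e^{i(\beta,x)},\qquad v'=\kappa q-v .
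\]
The localization does not change this potential $v$. Lemma 6 with $n=d$ bounds the left-hand side of (\ref{m2}) by $C\rho^{(d+2)\varepsilon/2}\kappa^2\rho^{(d-1)/2}$, which is again sufficient. The estimate (\ref{m1}) is proved below, in Estimations 1 and 2.

Now put $n_1=\min_tN(\delta,\cH(t))$ and $n_2=\max_tN(-\delta,\cH(t))$. Then
\[
|\widetilde N-n_1|\leq\max(n_2-n_1,0)+|N(\delta,\cH)-\widetilde N|+|N(-\delta,\cH)-\widetilde N| .
\]
Since $\Phi_\omega(\widetilde N)=\Phi_\omega(\widetilde N-n_1)$, the estimates (\ref{m1}), (\ref{m2}) and Lemma 7 yield
\[
n_2-n_1\geq c\rho^{\frac{d-1}2-\frac\varepsilon2}.
\]
If $n_1<n\leq n_2$, the continuous function $\kappa(\Lambda_n(t)-\rho^{2l})$ takes a value $\geq\delta$ and a value $<-\delta$. Hence the $n$th band contains the interval (\ref{interval}).
\end{proof}

\medskip
In the two estimations we are in case (B). Let $\Sigma$ be the projection onto the layer $\{\gamma\in S:|\gamma|>2\rho-B\}$. We let $H$ denote either $H_S$ or $H_S-\kappa\Sigma$, where $H_S$ has the potential $v$. For $Y\subset S$ we write $1_Y$ for the projection onto $Y$.

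\medskip
ESTIMATION 1. Let $H'$ be the restriction of $H$ to any subset of $S$, and let $Y,Y'$ be parts of this subset at distance at least $c\rho$. We prove that for every $m$
\begin{equation}\label{decay}
\|1_YG_\nu(H')1_{Y'}\|\leq C_m\rho^{-m}|\nu|^{-1},\qquad|\nu|\geq\eta .
\end{equation}
Call $\gamma$ a resonance point if the diagonal entry of $H'$ at $\gamma$ has modulus at most $2\sum|v_\beta|$. Such a point satisfies $|\gamma+t|^2=\rho^2+O(1)$, because $\kappa\leq1/\rho$. Put $K=B\rho^\varepsilon$, and join two resonance points if their distance is at most $K$. By Lemma 8, the connected components have diameter $O(K^d)=o(\rho)$. Their $K/2$-neighbourhoods are disjoint. Let $\Xi$ be the union of $Y$ and of those neighbourhoods that meet $Y$.

Let $\Delta$ be the set of points within distance $B$ of both $\Xi$ and its complement. Each of the neighbourhoods either lies in $\Xi$ or is disjoint from it. So $\Delta$ is at distance at least $K/2-B$ from all resonance points. It is also at distance at least $c\rho/2$ from $Y'$.

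Let $u=G_\nu(H')f$, where $f$ is supported in $Y'$ and $\|f\|=1$. Then $(H'+i\nu)1_\Xi u=[v,1_\Xi]u$, and hence
\[
\|1_Yu\|\leq C\kappa|\nu|^{-1}\|1_\Delta u\| .
\]
If a set contains no resonance points and no points of $Y'$, the equation for $u$ shows that the norm of $u$ on this set is at most half its norm on the $B$-neighbourhood of the set. Starting from $\Delta$, we can apply this $[K/4B]$ times. Since $\|u\|\leq1/\eta$ and $K/B=\rho^\varepsilon$, we get (\ref{decay}).

\medskip
ESTIMATION 2. We prove (\ref{m1}). Let $H_k$ be the restriction of $H$ to the set on which $A_k$ acts, and extend its resolvent by zero. The potential $v$ joins this set to the rest of $S$ only at distance at least $r-B$ from the support of $\chi_k$. So the resolvent identity and (\ref{decay}) give
\begin{equation}\label{loc}
\|(G_\nu(H)-G_\nu(H_k))\chi_k\|\leq C_m\rho^{-m}\nu^{-2},\qquad|\nu|\geq\eta .
\end{equation}
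We have $H_k=A_k$ unless the block meets the layer. In that case both matrices are at least $c\rho$, and they differ by at most $\kappa$ in norm. Thus in all cases $P(H_k)=P(A_k)$ and $\|G_\nu(H_k)u\|\leq C\|G_\nu(A_k)u\|$.

Write $u=\sum\chi_k(\chi_ku)$ and apply (\ref{loc}). The error term is absorbed, because $\|G_\nu(A)Ju\|\geq c\|u\|/(\rho+|\nu|)$. We get $\|G_\nu(H)u\|\leq C\|G_\nu(A)Ju\|$. By (\ref{dyadic}) this means that
\begin{equation}\label{factor}
\Theta(H)=T\,\Theta(A)J\quad\text{with }\|T\|\leq C .
\end{equation}
In particular $\int\|\Theta(H)\|_2^2\prec\rho^{d-1}$ by (\ref{wegner}).

By (\ref{fy}) and (\ref{loc}), $\Tr f_\eta(H)=\sum_k\Tr\chi_k^2f_\eta(H_k)+O(\rho^{-m})$ for every $m$. The function $f_\eta(x)$ differs from the indicator of $(-\infty,0)$ by at most $C\eta/(|x|+\eta)$. Therefore
\begin{equation}\label{low}
\int|N(0,H)-\widetilde N|\prec\eta\rho^{d-1}.
\end{equation}

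We now restore $v'$. Its Fourier coefficients vanish for $|\beta|\leq B$ and have $\ell^2$ norm at most $C\kappa B^{-s}$. Hence $Jv'J^*\in\cM(B,B^{-s})$. By (\ref{factor}) and Theorem 1$(b)$,
\[
\int\cR(\Theta(H)v'\Theta(H))\leq C\int\cR(\Theta(A)Jv'J^*\Theta(A))\prec\cE B^{-s-1}.
\]
The inequality for $s$ in (B) says that
\[
d+1-4l-\frac{s+1}{d+1}<\frac{d-1}2 .
\]
So for small $\varepsilon$ we have $\cE B^{-s-1}\leq\delta\rho^{d-1}$, that is, $\kappa^2B^{-s-1}\leq\delta$. Apply Lemma 5 to the pair $H+v'$, $H$ with the identity as the isometry, and then use Lemma 2 and (\ref{low}). This gives
\begin{equation}\label{high}
\int|N(\mu,H+v')-\widetilde N|\prec\delta\rho^{d-1},\qquad|\mu|\leq C\delta .
\end{equation}

It remains to pass from $S$ to $\Gamma$. The potential $v$ joins $\Gamma\setminus S$ only to the layer, and $\|v'\|_\infty\leq C\kappa B^{d/2-s}$. For $u$ supported in $S$ and $u'$ supported outside $S$, it follows that
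\[
2|(\kappa qu',u)|\leq\kappa\|\Sigma u\|^2+\delta'\|u\|^2+\tfrac12c\rho\|u'\|^2,\qquad\delta'=C\kappa^2B^{d-2s}\rho^{-1}.
\]
Here $\delta'\leq C\kappa^2B^{-s-1}\leq C\delta$, because $s>d$. As in Theorem 2,
\[
N(\mu,H_S+v')\leq N(\mu,\cH)\leq N(\mu+\delta',H_S-\kappa\Sigma+v').
\]
Applying (\ref{high}) to both choices of $H$, we obtain (\ref{m1}). This completes the proof of Theorem 4.

\begin{remark}
The natural conjecture is that boundedness of $q$ is enough in every dimension. It remains open for $d\geq8l-1$, that is, for the Schr\"odinger operator when $d\geq7$. There Theorem 3 shows only that high gaps, if any exist, have length $O(\lambda^{-1+\varepsilon})$. Our argument stops at the point where the error $\rho^{d-4l}$ of Theorem 2 reaches the size $\rho^{(d-1)/2}$ of the free Fourier coefficients. The exponent in (\ref{ids}) cannot be lowered: for $l=1$ and smooth $q\neq0$, the expansion of the integrated density of states contains the term $\lambda^{d/2-2}$ with a coefficient that is a nonzero multiple of $\int_Fq^2dx$ \cite{PSh}.
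\end{remark}

\end{document}
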